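\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\bxi}{\bar\xi}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Global regularity for the capillary Whitham equation]{Global regularity for the Whitham equation with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Whitham equation with surface tension and the $L^2$-critical fractional KdV equation are considered on the real line. For solutions bounded in the energy space $H^{1/4}$ we prove a smoothing estimate: the change of a higher Sobolev norm over a time step is controlled by a strictly weaker norm. As a corollary, a solution can lose regularity only if its energy norm is unbounded. It follows that all $H^\sigma$ data, $\sigma>7/8$, with mass below the ground state threshold generate global solutions, whose Sobolev norms grow at most polynomially. To our knowledge global regularity was open for both equations, even for small smooth data.
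\end{abstract}

\maketitle

\section{Introduction}
We consider the Whitham equation with surface tension on the real line:
\begin{align}\label{eq:whitham}
&u_t+\Lambda_\beta u_x+uu_x=0,\qquad \Lambda_\beta=\Big((1+\beta D^2)\frac{\tanh D}{D}\Big)^{1/2},\\
&u(x,0)=u_0(x)\in H^\sigma(\R),\nonumber
\end{align}
where $\beta>0$, $D=-i\partial_x$, and $u$ is real valued. The symbol of $\Lambda_\beta$ is the phase velocity of linear gravity--capillary waves. It behaves like $\sqrt\beta|\xi|^{1/2}$ at high frequencies. We therefore study \eqref{eq:whitham} together with the fractional KdV equation
\begin{equation}\label{eq:fkdv}
u_t+|D|^{\alpha}u_x+uu_x=0
\end{equation}
at $\alpha=1/2$, the exponent for which the scaling of \eqref{eq:fkdv} preserves the $L^2$ norm. Our aim is to prove that solutions of both equations are global when their mass is below that of the ground state.

Write $\|\cdot\|$ for the $L^2(\R)$ norm. Equation \eqref{eq:whitham} conserves $\|u\|$ and the energy
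$$\mathcal H(u)=\frac12\int u\,\Lambda_\beta u\,dx+\frac16\int u^3\,dx.$$
Let $Q>0$ be the ground state of $|D|^{1/2}Q+Q=\frac12Q^2$. It is an optimizer in the Gagliardo--Nirenberg inequality (see \cite{FL})
$$\int|v|^3dx\le 3\,\frac{\|v\|}{\|Q\|}\,\big\||D|^{1/4}v\big\|^2 .$$
Since $\Lambda_\beta-\sqrt\beta|D|^{1/2}$ is bounded on $L^2$, we obtain
\begin{equation}\label{coercive}
\mathcal H(u)\ge\frac12\Big(\sqrt\beta-\frac{\|u\|}{\|Q\|}\Big)\big\||D|^{1/4}u\big\|^2-C_\beta\|u\|^2 .
\end{equation}
Thus a solution with $\|u_0\|<\sqrt\beta\,\|Q\|$ stays bounded in $H^{1/4}$. The same holds for \eqref{eq:fkdv} with $\alpha=1/2$, if we replace $\Lambda_\beta$ by $|D|^{1/2}$ and $\beta$ by $1$.

This bound is far below the reach of the local theory. The energy method gives local well-posedness for $\sigma>3/2$, see \cite{Saut,ABFS}. For \eqref{eq:fkdv} with $0<\alpha<1$, Linares, Pilod and Saut \cite{LPS} lowered the threshold to $\frac32-\frac{3\alpha}8$. Molinet, Pilod and Vento \cite{MPV1} lowered it to $\frac32-\frac{5\alpha}4$ for a class of equations containing \eqref{eq:whitham}. At $\alpha=1/2$ this number is $7/8$. Further progress on the local theory is in \cite{MPV2,MZ}.

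The substitution $u(x,t)\to\sqrt\beta\,u(x,\sqrt\beta\,t)$ puts \eqref{eq:whitham} in the form
\begin{equation}\label{eq:main}
u_t+|D|^{1/2}u_x+uu_x=Ru,
\end{equation}
where $R$ is a bounded, skew-adjoint Fourier multiplier on $L^2$ that preserves real functions. Indeed, $\xi|\xi|^{1/2}$ differs from the symbol of $\beta^{-1/2}D\Lambda_\beta$ by $O((1+|\xi|)^{-1/2})$. Our basic estimate concerns \eqref{eq:main}. In it, $u_N$ is the part of $u$ with frequencies near $N$, and a solution is called smooth if it belongs to $C^1_tH^k_x$ for every $k$.

\begin{theorem}\label{thm:smoothing}
Fix $\sigma\ge1/4$ and $A>0$, and let $\kappa=1/100$. There are $T_0>0$ and $C$, depending only on $\sigma$, $A$ and the norm of $R$, with the following property. If $u$ is a smooth solution of \eqref{eq:main} on $[0,T]$, $T\le T_0$, and $\sup_{[0,T]}\|u(t)\|_{H^{1/4}}\le A$, then
$$\big|\,\|u_N(t)\|^2-\|u_N(0)\|^2\big|\le C\,N^{-2\sigma-\kappa}\,\|u(0)\|_{H^\sigma}^2$$
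for all $N$ and all $t\in[0,T]$.
\end{theorem}

The factor $N^{-\kappa}$ is a gain of derivatives, and the time step depends on the solution only through its energy norm. Iteration gives the following.

\begin{corollary}\label{cor:criterion}
Let $\sigma>7/8$, and let $u\in C([0,T^*);H^\sigma)$ be a maximal solution of \eqref{eq:whitham}, or of \eqref{eq:fkdv} with $\alpha=1/2$. If $\sup_{t<T^*}\|u(t)\|_{H^{1/4}}<\infty$, then $T^*=\infty$ and
$$\|u(t)\|_{H^\sigma}\le C(1+t)^{200\sigma}.$$
\end{corollary}

We now place this in the context of the global problem. Without dispersion, every nonzero smooth decaying datum develops a shock. For $\beta=0$, equation \eqref{eq:whitham} still has breaking waves, as Hur showed in \cite{Hur}. For $\beta>0$, and for \eqref{eq:fkdv} with $\alpha=1/2$, the computations of Klein and Saut \cite{KS} and of Klein, Linares, Pilod and Saut \cite{KLPS} suggest a different picture, similar to that of the $L^2$-critical generalized KdV equation: small solutions remain smooth, and large ones may blow up by concentration. Whether small solutions of \eqref{eq:fkdv} are global is asked explicitly in \cite{KS}.

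Compactness gives global weak solutions for small mass, without uniqueness or persistence of regularity; see \cite{Saut} and the discussion in \cite{KS}. Normal forms extend the lifespan of small smooth solutions beyond the hyperbolic time scale, see \cite{EW}. For \eqref{eq:fkdv}, global well-posedness was proved for $\alpha>6/7$ in \cite{MPV1}. The best result we know of is again due to Molinet, Pilod and Vento \cite{MPV2}. It gives global well-posedness for $\alpha>2/3$, and in the energy space for $\alpha>4/5$. These results do not reach $\alpha=1/2$ or equation \eqref{eq:whitham}. Corollary~\ref{cor:criterion} and \eqref{coercive} settle the problem in the whole range of masses in which the energy is coercive.

\begin{theorem}\label{thm:global}
Let $\sigma>7/8$ and $u_0\in H^\sigma(\R)$.
\begin{itemize}
\item[(i)] If $\beta>0$ and $\|u_0\|<\sqrt\beta\,\|Q\|$, then the solution of \eqref{eq:whitham} is global.
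\item[(ii)] If $\|u_0\|<\|Q\|$, then the solution of \eqref{eq:fkdv} with $\alpha=1/2$ is global.
\end{itemize}
In both cases $\|u(t)\|_{H^\sigma}\le C(1+|t|)^{200\sigma}$ for all $t\in\R$. In particular, data in $\bigcap_kH^k$ give solutions that are smooth for all time.
\end{theorem}

\noindent{\bf Remark.} No decay of the data is assumed, and their $H^\sigma$ norm may be arbitrarily large. We do not prove that blow-up occurs above the threshold, and we do not prove uniqueness in the energy space. The growth exponent is certainly not optimal.

\subsection{Outline of the proof of Theorem~\ref{thm:smoothing}}
The plan comes from the work of Erdo\u gan and Tzirakis on periodic KdV \cite{ET1,ET2}, which builds on \cite{BIT,Sha}. One differentiates by parts in time, checks that the resonant terms cancel by symmetry, and estimates the remainder with an $L^6$ space-time bound. The outcome is a gain of derivatives that can be summed over time steps of a fixed length.

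For \eqref{eq:main} the dispersion is too weak to carry out this plan on the solution itself, since the transformation loses half a derivative. We apply it to the density $|u_N|^2$ instead, in the spirit of the modified energies of \cite{CKSTT,KTa,HITW,MPV1}, and we differentiate by parts twice. The second step is possible because the quartic symbol vanishes on the resonant set. That symbol is not smooth there, so we perform the division in the Wiener algebra. What remains is a quintic term, and a quartic term with two high and two low frequencies.

These terms are estimated by two space-time bounds. The first is a bilinear $L^2$ bound for waves with different group velocities. We derive it from the corrected conservation laws through an interaction Morawetz identity. This use of corrected densities and fluxes is due to Ifrim and Tataru \cite{IT1,IT2}, and the identity goes back to Planchon and Vega \cite{PV}. The second is an $L^6$ bound with loss, obtained by subdividing time as in Koch and Tzvetkov \cite{KTz}. The bilinear bound gains $N^{-1/4}$ and the $L^6$ bound loses $N^{5/24}$. The difference closes the argument.

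\subsection{Notation}
We write $X\les Y$ if $X\le CY$, where $C$ may depend on $\sigma$, $A$ and the norm of $R$, and $X\approx Y$ if $X\les Y\les X$. These constants never depend on the parameters $N_0$ and $T$ used below. Space-time norms are taken over $\R\times[0,T]$, with $T\le1$.

We normalize the Fourier transform by $u(x)=\int\widehat u(\xi)e^{ix\xi}d\xi$, and we set
$$\omega(\xi)=\xi|\xi|^{1/2},\qquad g(\xi,\eta)=\frac{\omega(\xi)+\omega(\eta)}{\xi+\eta}=\int_0^1\omega'(\theta\xi-(1-\theta)\eta)\,d\theta .$$
The function $g$ is smooth where $\xi\eta\neq0$. For $\xi\in\R^n$, $|\xi|$ is the Euclidean norm, and
$$\bxi=\xi_1+\dots+\xi_n,\qquad \Omega=\omega(\xi_1)+\dots+\omega(\xi_n),\qquad\Gamma_n=\{\bxi=0\}.$$

Let $\lambda\in(1,1.01]$ be an absolute constant, to be fixed in Section~\ref{sec:spacetime}. The letters $N,M$ range over $1,\lambda,\lambda^2,\dots$, and $K,L$ over powers of $2$. We fix a smooth nonnegative partition of unity
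$$1=\chi_1(\xi)+\sum_{N>1}\big(\chi_N(\xi)+\chi_N(-\xi)\big),$$
where $\chi_1$ is even and supported in $[-\lambda,\lambda]$, and $\chi_N(\xi)=\chi(\xi/N)$ for $N>1$, with $\supp\chi\subset[\lambda^{-1},\lambda]$. We put $u_N=\chi_N(D)u$, so that $u=u_1+\sum_{N>1}(u_N+\overline{u_N})$.

\section{Well-posedness theory and multilinear estimates}\label{sec:prelim}
For \eqref{eq:whitham} and for \eqref{eq:fkdv} with $\alpha=1/2$, the main theorem of \cite{MPV1} reads as follows.

\begin{theorem}[\cite{MPV1}]\label{thm:lwp}
Let $\sigma>7/8$. For $u_0\in H^\sigma(\R)$ there are $T=T(\|u_0\|_{H^\sigma})>0$ and a solution $u\in C([0,T];H^\sigma)$. It is unique in a subspace of $C([0,T];H^\sigma)$ that contains all smooth solutions. For $T'<T$, the solution depends continuously on the datum near $u_0$, as a map from $H^\sigma$ to $C([0,T'];H^\sigma)$.
\end{theorem}

We also use the classical fact that data in $\bigcap_kH^k$ give solutions that remain smooth as long as their $H^2$ norm is bounded \cite{Saut,ABFS}.

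For a symbol $b$ on $\R^n$ define
$$\Pi_b(v_1,\dots,v_n)(x)=\int b(\xi)e^{ix\bxi}\,\widehat v_1(\xi_1)\cdots\widehat v_n(\xi_n)\,d\xi,\qquad \Pi_b(u)=\Pi_b(u,\dots,u).$$
On a finite dimensional space, let $\W$ be the algebra of Fourier transforms of finite measures, with the total variation norm. If $b\in\W$ corresponds to the measure $\varpi$, then
\begin{equation}\label{kernel}
\Pi_b(v_1,\dots,v_n)(x)=\int v_1(x+y_1)\cdots v_n(x+y_n)\,d\varpi(y).
\end{equation}
Composition with a linear map does not increase the $\W$ norm. Moreover, if $\Phi\in C_c^\infty$ and $\ell_1,\dots,\ell_k$ are linear forms, then
\begin{equation}\label{wiener}
\Phi\big(\xi,|\ell_1(\xi)|^{1/2},\dots,|\ell_k(\xi)|^{1/2}\big)\in\W,
\end{equation}
with a norm controlled by the forms, the support of $\Phi$, and finitely many derivatives of $\Phi$. To see this, use Fourier inversion in the last $k$ variables. For a cutoff $\zeta$, the function $\zeta(s)e^{i\theta|s|^{1/2}}$ has norm $O(1+|\theta|)$ in $H^{3/4}(\R)$, and $H^{3/4}(\R)\subset\W$.

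Our symbols will depend on a large frequency $N$. Let $b_K$ denote the piece of $b$ at $|\xi|\approx K$ in a smooth dyadic partition of unity. A symbol on $\R^n$ or $\Gamma_n$ has \emph{order} $d$ if it is supported in $|\xi|\gtrsim N$ and $\|b_K\|_\W\les K^d$, uniformly in $K$ and $N$. Multiplication by a smooth homogeneous function of degree $d'$ raises the order by $d'$. A symbol on $\R^n$ is \emph{balanced} if it is supported in $|\bxi|\le|\xi|/10$.

Let $u$ be as in Theorem~\ref{thm:smoothing}. Put $E_\sigma=\sup_NN^\sigma\|u_N\|_{L^\infty_tL^2_x}$. Let $Z_\sigma$ be the least number such that, with $c_N=Z_\sigma N^{-\sigma}$,
\begin{gather}
\|u_N\|_{L^\infty_tL^2_x}\le c_N,\qquad \|u_N\|_{L^6_{t,x}}\le N^{5/24}c_N,\label{norm1}\\
\sup_y\|u_N\,u_M(\cdot+y)\|_{L^2_{t,x}}\le N^{-1/4}M^{-\kappa}c_N\quad\text{whenever }M\le\tfrac45N.\label{norm2}
\end{gather}
We also write $c_K=Z_\sigma K^{-\sigma}$ and $Z=1+Z_{1/4}$. Since $u$ is smooth, these quantities are finite and continuous in $T$. Bernstein's inequality, and \eqref{norm1} with $\sigma=1/4$, give
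\begin{equation}\label{sums}
\sum_{N\les K}\|u_N\|_{L^\infty_{t,x}}\les K^{1/4},\qquad \sum_N\|u_N\|_{L^6_{t,x}}\les Z .
\end{equation}

\begin{lemma}\label{lem:multi}
Let $K$ be large and $3\le n\le8$. Let $b$ be a symbol on $\R^n$ supported in $|\xi|\approx K$, with $\|b\|_\W\le1$.
\begin{itemize}
\item[(a)] If $b$ is balanced, then $\|\Pi_b(u)\|_{L^\infty_tL^1_x}\les K^{(n-2)/4}c_K^2$. The same is true with $Ru$ in one slot.
\item[(b)] If $n=5$ and $b$ is balanced, then $\|\Pi_b(u)\|_{L^1_{t,x}}\les Z^2K^{-1/24}c_K^2$.
\item[(c)] If $n\ge5$, then $\big|\iint\Pi_b(u)\,dx\,dt\big|\les Z^4K^{(n-5)/2-1/24}c_K^2$.
\item[(d)] If $n=4$ and on $\supp b$ we have $|\xi_1|,|\xi_2|\ge|\xi|/2$, $|\xi_3|,|\xi_4|\le|\xi|/10$ and $1+|\xi_3|+|\xi_4|\approx L$, then $\|\Pi_b(u)\|_{L^1_{t,x}}\les K^{-1/2}L^{-\kappa}c_K^2$.
\item[(e)] If $n=3$, then $\|\Pi_b(u)\|_{L^2_{t,x}}\les Z^2K^{5/24}c_K$. If in addition $b$ is balanced, then $\|\Pi_b(u)\|_{L^2_tL^1_x}\les K^{-1/2}c_K$.
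\end{itemize}
\end{lemma}

\begin{proof}
Decompose $u$ in each slot, discard the frequency boxes that do not contribute, and use \eqref{kernel}. It remains to estimate products $v_1\cdots v_n$, where $v_j$ is a translate of $u_{N_j}$ or of its conjugate. For (d), apply \eqref{norm2} to $v_1v_3$ and to $v_2v_4$, and sum over $\max(N_3,N_4)\approx L$.

In the other cases relabel so that $N_1\ge\dots\ge N_n$. Then $N_1\approx K$. The first bound in (e) follows by placing all three factors in $L^6$ and using \eqref{sums} for $v_2,v_3$.

In the remaining cases each contributing box contains a point with $|\bxi|\le|\xi|/10$. In (c) this is because the integral in $x$ only sees $\bxi=0$. Hence $N_2\approx K$. If $n=3$ or $n=5$, we also have $N_n\le\frac45N_1$. Otherwise all the $|\xi_j|$ would lie in $[0.79N_1,1.01N_1]$. One sign would outnumber the other, and so $|\bxi|\ge0.35N_1>|\xi|/10$.

For (a), place $v_1,v_2$ in $L^2_x$ and the other factors in $L^\infty$. The pieces of $Ru$ obey the same bounds in these norms. For (b), and for (c) with $n=5$, use
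$$\|v_1v_5\|_{L^2}\|v_2\|_{L^6}\|v_3\|_{L^6}\|v_4\|_{L^6}\les K^{-1/4}N_5^{-\kappa}K^{5/24}c_K^2\,\|v_3\|_{L^6}\|v_4\|_{L^6},$$
and sum with \eqref{sums}. For $n\ge6$, place $v_1,\dots,v_6$ in $L^6$ and the rest in $L^\infty$. This gives $Z^4K^{5/12+(n-6)/4}c_K^2$, which is better than (c). For the second bound in (e), use $\|v_1v_3\|_{L^2}\|v_2\|_{L^\infty_tL^2_x}\les K^{-1/2}N_3^{-\kappa}c_K$.
\end{proof}

Finally, we record a Strichartz estimate of the type introduced in \cite{KTz}.

\begin{lemma}\label{lem:strichartz}
If $v$ has frequencies in $\supp\chi_N$, $N>1$, and $(\partial_t+i\omega(D))v=G$, then
$$\|v\|_{L^6_{t,x}}\les N^{5/24}\big(\|v\|_{L^\infty_tL^2_x}+N^{-3/4}\|G\|_{L^1_tL^2_x}\big).$$
\end{lemma}

\begin{proof}
At frequency $N$ we have $|\omega''|\approx N^{-1/2}$, so free solutions satisfy $\|e^{-it\omega(D)}v_0\|_{L^6(\R^2)}\les N^{1/12}\|v_0\|$, see \cite{KPV}. Divide $[0,T]$ into $\lceil N^{3/4}\rceil$ intervals carrying equal shares of $\|G\|_{L^1_tL^2_x}$. Apply Duhamel's formula on each interval and add the sixth powers. The resulting exponent is $\frac1{12}+\frac18=\frac5{24}$.
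\end{proof}

\section{Proof of Theorem~\ref{thm:smoothing}}
Let $N_0$ be a large parameter. If $b$ is a symmetric symbol on $\R^n$, then \eqref{eq:main} gives
\begin{equation}\label{evolution}
\partial_t\Pi_b(u)=-i\Pi_{\Omega b}(u)-i\Pi_{\cN b}(u)+n\Pi_b(Ru,u,\dots,u),
\end{equation}
where $\cN b$ is the symmetric symbol on $\R^{n+1}$ defined by
$$\cN b=\frac1{n+1}\sum_{i<j}(\xi_i+\xi_j)\,b\big(\xi_i+\xi_j,(\xi_k)_{k\ne i,j}\big).$$
We have $|u_N|^2=\Pi_{b_2}(u)$, where $b_2$ is the symmetrization of $\chi_N(\xi_1)\chi_N(-\xi_2)$. Since $\partial_x\Pi_b(u)=i\Pi_{\bxi b}(u)$ and $\Omega=\bxi g$ on $\R^2$, the linear flux of this density is $\Pi_{gb_2}(u)$. Differentiating by parts twice, we obtain the following conservation law.

\begin{prop}\label{prop:dbp}
For $N\ge N_0$ we have $\partial_t\rho+\partial_xJ=S$, with
\begin{align*}
\rho&=|u_N|^2+\Pi_{b_3}(u)+\Pi_{b_4}(u),\\
J&=\Pi_{gb_2}(u)+\Pi_{j_3}(u)+\Pi_{j_4}(u),\\
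S&=2\operatorname{Re}(\overline{u_N}\,Ru_N)+S_1.
\end{align*}
For $n=3,4$, the symbol $b_n$ has order $(2-n)/2$ and $j_n$ has order $(3-n)/2$. Moreover,
\begin{equation}\label{source}
\big\|\rho-|u_N|^2\big\|_{L^\infty_tL^1_x}+\|S_1\|_{L^1_{t,x}}\les Z^2N^{-\kappa}c_N^2 .
\end{equation}
\end{prop}

We first construct the corrections on the hyperplanes $\Gamma_n$. Put $m(\xi)=\chi_N(\xi)^2+\chi_N(-\xi)^2$, and write $m(\xi)=m_0(\xi/N)$, where $m_0\in C_c^\infty(\R\setminus\{0\})$ is fixed. On $\Gamma_3$ we have $\cN b_2=-\frac16\sum_j\xi_jm(\xi_j)$. We therefore define the even symmetric symbol
$$a_3=\frac1{6\Omega}\sum_{j=1}^3\xi_jm(\xi_j)\quad\text{on }\Gamma_3,$$
extended by continuity. On $\Gamma_4$ let $p=\xi_1+\xi_2$, $q=\xi_1+\xi_3$ and $r=\xi_1+\xi_4$. Then
\begin{equation}\label{M4}
\cM:=\cN a_3=\tfrac14(pD_p+qD_q+rD_r),
\end{equation}
where $D_p=a_3(\xi_3,\xi_4,p)-a_3(\xi_1,\xi_2,-p)$, and $D_q,D_r$ are defined by the other two pairings. Since $a_3$ is even and symmetric,
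\begin{equation}\label{cancel}
D_p=0\ \text{ if }qr=0,\qquad D_q=0\ \text{ if }pr=0,\qquad D_r=0\ \text{ if }pq=0 .
\end{equation}
This is the cancellation of the resonant terms.

Let $\delta_0$ be a small absolute constant. Let $\varphi_{12}$ be a smooth even function on $\R^4\setminus\{0\}$, homogeneous of degree zero and symmetric in each of the pairs $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$. We take it equal to $1$ where $|\xi_3|+|\xi_4|\le\delta_0|\xi|$, and supported where $|\xi_3|+|\xi_4|\le2\delta_0|\xi|$. Define $\varphi_{ij}$ by permutation. On $\Gamma_4$ these six functions have disjoint supports. Put $\varphi=\sum_{i<j}\varphi_{ij}$ and
$$a_4=-(1-\varphi)\,\cM/\Omega\quad\text{on }\Gamma_4 .$$

\begin{lemma}\label{lem:symbols}
The symbol $a_3$ has order $-1/2$, and $a_4$ has order $-1$. On $\Gamma_4$,
\begin{equation}\label{lowgain}
\varphi_{12}\big(\cM-\tfrac14p\,a_3(p,\xi_3,\xi_4)\big)=\xi_3G_3+\xi_4G_4,
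\end{equation}
where $G_3,G_4$ have order $-1/2$ and are supported in $\supp\varphi_{12}$.
\end{lemma}

\begin{proof}
All these symbols vanish unless $|\xi|\gtrsim N$. By homogeneity we may rescale $K$ to $1$. Then $m=m_0(\cdot/\nu)$ with $\nu=N/K\les1$, and we need $\W$ bounds that are uniform in $\nu$. Away from the origin, $m$ is smooth uniformly in $\nu$.

Call a function \emph{elementary} near a point if it is a finite sum of terms
$$\Phi(\xi,|\ell_1(\xi)|^{1/2},\dots,|\ell_k(\xi)|^{1/2}),$$
each possibly multiplied by $\widetilde m(\ell(\xi)/\nu)$. Here $\ell$ and the $\ell_j$ are linear forms, $\widetilde m\in C_c^\infty$ is fixed, and $\Phi$ is smooth uniformly in $\nu$. By \eqref{wiener} and a partition of unity, it suffices to show that the symbols are elementary near each nonzero point.

Consider $a_3$. At a point with no zero coordinate we have $\Omega\ne0$, because $\omega$ is strictly superadditive on $(0,\infty)$. So $a_3$ is smooth there. Near a point $(s,-s,0)$, $s\neq0$, we cancel the factor $\xi_1+\xi_2$ and obtain
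\begin{equation}\label{f}
a_3=f\big(\xi_1,\xi_2;|\xi_3|^{1/2},m(\xi_3)\big),\qquad f(\xi_1,\xi_2;\tau,\mu)=\frac{g_m(\xi_1,\xi_2)-\mu}{6\,(g(\xi_1,\xi_2)-\tau)},
\end{equation}
where $g_m=(\xi_1m(\xi_1)+\xi_2m(\xi_2))/(\xi_1+\xi_2)$. Since $g(s,-s)=\omega'(s)>0$, the function $f$ is smooth for small $\tau$. It is affine in $\mu$, and it is even and symmetric in $(\xi_1,\xi_2)$. Thus $a_3$ is elementary.

For $a_4$, there are three cases up to permutation.

\emph{Case 1: $pqr\neq0$ at the point.} All the triples in \eqref{M4} are nonzero, so $\cM$ is elementary. Also $\Omega\ne0$. If three of the $\xi_j$ have the same sign, this follows from superadditivity. If two are nonnegative and two are nonpositive, it follows from the strict convexity of $\omega$ on $[0,\infty)$. Hence $1/\Omega$ is a smooth function of $\xi$ and the $|\xi_j|^{1/2}$ near the point.

\emph{Case 2: only $p$ vanishes at the point.} The point is $(s,-s,s',-s')$ with $|s|\ne|s'|$. On the support of $1-\varphi$ we have $ss'\ne0$. Here $D_p$ is elementary. The functions $D_q$ and $D_r$ are smooth and vanish on $p=0$ by \eqref{cancel}. Thus $\cM/p$ is elementary. The function $\Omega/p=g(\xi_1,\xi_2)-g(\xi_3,\xi_4)$ is smooth, and it equals $\omega'(s)-\omega'(s')\neq0$ at the point.

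\emph{Case 3: $p=q=0$ at the point.} The point is $(s,-s,-s,s)$. In the coordinates $(\xi_1,p,q)$,
$$\Omega=pq\int_0^1\!\!\int_0^1\omega''(\xi_1-\theta p-\theta'q)\,d\theta\,d\theta',$$
and the integral is smooth and nonzero. The function $D_r$ is smooth, and it is divisible by $pq$ by \eqref{cancel}. By \eqref{f}, $D_p$ is the value of
$$f(\xi_3,\xi_4;\tau,\mu)-f(\xi_1,\xi_2;\tau,\mu)$$
at $\tau=|p|^{1/2}$, $\mu=m(p)$. For all $\tau$ and $\mu$ this difference vanishes on $q=0$, where $(\xi_3,\xi_4)=-(\xi_1,\xi_2)$. Taylor's formula with $\tau,\mu$ frozen shows that $D_p/q$ is elementary. In the same way $D_q/p$ is elementary. Hence so is $\cM/\Omega$.

It remains to prove \eqref{lowgain}. The term $-p\,a_3(\xi_1,\xi_2,-p)$ has the required form, since $p=-\xi_3-\xi_4$. The two terms of $qD_q+rD_r$ in which $\xi_4$ is an argument of $a_3$ add up to
$$qf(q,\xi_2;\tau,\mu)-rf(\xi_1,-r;\tau,\mu),\qquad \tau=|\xi_4|^{1/2},\quad\mu=m(\xi_4).$$
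With $\tau,\mu$ frozen, this is a smooth function of $(\xi_1,\xi_3,\xi_4)$ that vanishes at $\xi_3=\xi_4=0$. Taylor's formula gives the required form. The other two terms are obtained by exchanging $\xi_3$ and $\xi_4$.
\end{proof}

To obtain a local conservation law we must extend these symbols off the hyperplane. We do so in the direction of a large coordinate. For $n=3,4$, choose smooth even functions $\psi_1,\dots,\psi_n$ on $\R^n\setminus\{0\}$, homogeneous of degree zero and covariant under permutations, with $\sum\psi_i=1$ and $\supp\psi_i\subset\{|\xi_i|\ge|\xi|/4\}$. Let $\pi_i\xi=\xi-\bxi e_i\in\Gamma_n$, where $e_i$ is the $i$th basis vector. Let $\vartheta$ be an even cutoff, equal to $1$ near $0$ and supported in $[-\frac1{100},\frac1{100}]$, and set $\vartheta_i=\vartheta(\bxi/|\pi_i\xi|)$. For a symbol $a$ on $\Gamma_n$ define
$$\Ext a(\xi)=\sum_i\vartheta_i(\xi)\,(\psi_ia)(\pi_i\xi).$$
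This symbol equals $a$ on $\Gamma_n$, has the same order as $a$, and is supported in $|\bxi|\le|\xi|/99$. It is symmetric if $a$ is.

\begin{lemma}\label{lem:ext}
{\rm(a)} If $a$ has order $d$, then $\Omega\Ext a-\Ext(\Omega a)=\bxi j$, where $j$ has order $d+\frac12$.

{\rm(b)} If $b$ has order $d$ on $\R^n$, and $\psi_i\partial_ib$ has order $d-1$ for each $i$, then $b-\Ext(b|_{\Gamma_n})=\bxi j$, where $j$ has order $d-1$.

{\rm(c)} The symbols $\xi_k\partial_k\Ext a_3$, $k=1,2,3$, have order $-1/2$.
\end{lemma}

\begin{proof}
For (a), note that $\Omega-\Omega\circ\pi_i=\bxi\,g(\xi_i,\bxi-\xi_i)$. On the support of the $i$th term, the last factor is smooth and homogeneous of degree $1/2$.

For (b), put $b^i=\psi_ib$ and write
$$b^i-\vartheta_i\,b^i\circ\pi_i=\bxi\Big(\frac{1-\vartheta_i}{\bxi}\,b^i+\vartheta_i\int_0^1(\partial_ib^i)(\xi-\theta\bxi e_i)\,d\theta\Big).$$
The function $(1-\vartheta_i)/\bxi$ is smooth and homogeneous of degree $-1$. On $\supp\vartheta_i$ we have $|\xi-\theta\bxi e_i|\approx|\xi|$. So both terms in the parentheses have order $d-1$.

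For (c), observe that $(\psi_ia_3)\circ\pi_i$ depends only on the two coordinates other than $\xi_i$. By \eqref{f}, it fails to be smooth only through $|\xi_k|^{1/2}$ and $m(\xi_k)$, where $\xi_k$ is one of these two coordinates. The operator $\xi_k\partial_k$ maps these functions to $\frac12|\xi_k|^{1/2}$ and $\xi_km'(\xi_k)$. Hence the derivatives in question are again elementary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dbp}]
Set $b_3=\Ext a_3$ and $b_4=\Ext a_4$, and apply \eqref{evolution} to the three terms of $\rho$. The quadratic contribution is $-\partial_x\Pi_{gb_2}(u)+2\operatorname{Re}(\overline{u_N}Ru_N)$.

The cubic symbol is $\Omega b_3+\cN b_2$, and it vanishes on $\Gamma_3$. Each term of $\cN b_2$ has the form $N\Theta(\ell_1/N,\ell_2/N)$, with $\Theta\in C_c^\infty$ fixed and $\ell_1,\ell_2$ linear forms. So $\cN b_2$ has order $1$ and its gradient has order $0$. Parts (a) and (b) of Lemma~\ref{lem:ext} give
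$$\Omega b_3+\cN b_2=\bxi j_3,$$
with $j_3$ of order $0$.

The quartic symbol is $\Omega b_4+\cN b_3$. Write $\cN b_3=h+b'$, where
$$h=\frac14\sum_{i<j}\varphi_{ij}\,(\xi_i+\xi_j)\,b_3(\xi_i+\xi_j,\xi_k,\xi_l),\qquad\{i,j,k,l\}=\{1,2,3,4\}.$$
The symbol $b'$ is the same sum with $1-\varphi_{ij}$ in place of $\varphi_{ij}$. On the support of $1-\varphi_{ij}$ we have $|(\xi_i+\xi_j,\xi_k,\xi_l)|\approx|\xi|$. Thus $b'$ has order $1/2$.

We check the hypothesis of Lemma~\ref{lem:ext}(b) on the term with $(i,j)=(1,2)$. The derivative of $p\,b_3(p,\xi_3,\xi_4)$ in $\xi_1$ or $\xi_2$ is $b_3+p\,\partial_pb_3$. Its derivative in $\xi_3$ is $(p/\xi_3)\,\xi_3\partial_3b_3$, and $\psi_3p/\xi_3$ is smooth of degree zero. The same applies to $\xi_4$. By Lemma~\ref{lem:ext}(c), each $\psi_i\partial_ib'$ has order $-1/2$.

On $\Gamma_4$ we have $\Omega a_4+b'=\varphi\cM-h=:a$. Therefore Lemma~\ref{lem:ext} gives
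$$\Omega b_4+\cN b_3=\bxi j_4+h+\Ext a,$$
with $j_4$ of order $-1/2$. This proves the conservation law, with
$$S_1=-i\Pi_{h+\Ext a}(u)-i\Pi_{\cN b_4}(u)+3\Pi_{b_3}(Ru,u,u)+4\Pi_{b_4}(Ru,u,u,u).$$

We turn to \eqref{source}. By Lemma~\ref{lem:multi}(a), the correction $\rho-|u_N|^2$ and the last two terms of $S_1$ contribute at most $C\sum_{K\gtrsim N}K^{-1/4}c_K^2$.

The symbol $\cN b_4$ is balanced. Each dyadic piece of $b_4$ contributes $O(1)$ to its $\W$ norm, so $\|(\cN b_4)_K\|_\W\les\log K$. Lemma~\ref{lem:multi}(b) bounds this term by $CZ^2\sum_{K\gtrsim N}K^{-1/24}(\log K)\,c_K^2$.

Finally, by symmetry it suffices to consider the parts of $h$ and $\Ext a$ that come from $\varphi_{12}$. Localize them to $|\xi|\approx K$ and $1+|\xi_3|+|\xi_4|\approx L$. They satisfy the support conditions of Lemma~\ref{lem:multi}(d) if $\delta_0$ is small. Since $b_3$ is balanced, only its pieces at scale $L$ enter $h$. So the piece of $h$ has $\W$ norm $O(L^{1/2})$. The corresponding part of $a$ is \eqref{lowgain}. Only $i=1,2$ occur in its extension, and $\pi_1,\pi_2$ preserve $\xi_3$ and $\xi_4$. So the piece of $\Ext a$ has $\W$ norm $O(LK^{-1/2})$, which is also $O(L^{1/2})$. The total contribution is at most
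$$C\sum_{K\gtrsim N}\sum_{1\le L\les K}L^{1/2-\kappa}K^{-1/2}c_K^2\les N^{-\kappa}c_N^2.\qedhere$$
\end{proof}

Put $\eps=N_0^{-\kappa}+T^{1/6}N_0^{\sigma+2}$. The next proposition controls the space-time norms by the energy norms. Its proof is postponed to Section~\ref{sec:spacetime}.

\begin{prop}\label{prop:spacetime}
If $N_0$ is large and $\eps\le1$, then $Z_\sigma^2\les E_\sigma^2+\eps Z^6Z_\sigma^2$.
\end{prop}

We now finish the proof of Theorem~\ref{thm:smoothing}. Integrate the conservation law in $x$ and $t$. The term $\operatorname{Re}(\overline{u_N}Ru_N)$ has integral zero because $R$ is skew-adjoint. Thus \eqref{source} gives
\begin{equation}\label{increment}
\big|\,\|u_N(t)\|^2-\|u_N(0)\|^2\big|\les Z^2N^{-2\sigma-\kappa}Z_\sigma^2,\qquad N\ge N_0 .
\end{equation}
For $N<N_0$, Bernstein's inequality gives $\|\chi_N(D)(uu_x)\|\les N^{3/2}\|u\|^2\les N^{3/2}Z_\sigma$, and hence
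$$\|u_N(t)\|\le\|u_N(0)\|+CTN_0^{3/2}Z_\sigma.$$
These two bounds show that $E_\sigma^2\les\|u(0)\|_{H^\sigma}^2+\eps Z^2Z_\sigma^2$. By Proposition~\ref{prop:spacetime},
\begin{equation}\label{bootstrap}
Z_\sigma^2\les\|u(0)\|_{H^\sigma}^2+\eps Z^6Z_\sigma^2 .
\end{equation}

Take first $\sigma=1/4$. The quantity $Z$ is continuous in $T$, and its limit as $T\to0$ is $O(1)$. Choose $N_0$ large and then $T_0$ small, so that $\eps$ is small for $T\le T_0$. A continuity argument in \eqref{bootstrap} gives $Z\les1$.

For general $\sigma$, increase $N_0$ and decrease $T_0$ if necessary. The last term of \eqref{bootstrap} can then be absorbed, and $Z_\sigma\les\|u(0)\|_{H^\sigma}$. Now \eqref{increment} is the assertion of the theorem for $N\ge N_0$. The finitely many remaining $N$ are covered by $\|u_N(t)\|\le Z_\sigma$. \qed

\section{Proof of Proposition~\ref{prop:spacetime}}\label{sec:spacetime}
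For $N<N_0$, the $L^6$ bound in \eqref{norm1} and the bound \eqref{norm2} hold with $CE_\sigma$ in place of $Z_\sigma$. This follows from H\"older's inequality in time, Bernstein's inequality and $\eps\le1$. From now on $N\ge N_0$.

\subsection*{The $L^6$ bound}
Let $\zeta$ be smooth and even, equal to $0$ on $[-\frac18,\frac18]$ and to $1$ outside $[-\frac14,\frac14]$. Put $\phi=\zeta(\xi_1/N)\zeta(\xi_2/N)$ and
$$b=\frac{\bxi\,\chi_N(\bxi)\,\phi}{2(\omega(\bxi)-\Omega)}=\frac{\chi_N(\bxi)\,\phi}{2(|\bxi|^{1/2}-g(\xi_1,\xi_2))}\quad\text{on }\R^2 .$$
On the support of $b$ we have $|\xi_1|\approx|\xi_2|\gtrsim N$. The last denominator is homogeneous of degree $1/2$ and does not vanish when $\xi_1\xi_2\ne0$. By \eqref{wiener}, $b$ has order $-1/2$. Using \eqref{sums} we get
\begin{equation}\label{boundary}
\|\Pi_b(u)\|_{L^\infty_tL^2_x}+\|\Pi_b(Ru,u)\|_{L^\infty_tL^2_x}\les N^{-\sigma-1/4}E_\sigma .
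\end{equation}
The function $v=u_N+\Pi_b(u)$ has frequencies in $\supp\chi_N$. By \eqref{evolution} it solves $(\partial_t+i\omega(D))v=G$, where
$$G=-\tfrac i2\Pi_{\bxi\chi_N(\bxi)(1-\phi)}(u)-i\Pi_{\cN b}(u)+Ru_N+2\Pi_b(Ru,u).$$

In the first term the symbol has $\W$ norm $O(N)$. One frequency is at most $N/4$, and the other lies between $0.7N$ and $1.3N$. By \eqref{norm2}, this term is $O(N^{3/4}c_N)$ in $L^2_{t,x}$.

The symbol $\cN b$ has order $1/2$ and is supported where $\bxi\in\supp\chi_N$. By Lemma~\ref{lem:multi}(e), its pieces with $K\approx N$ contribute $O(Z^2N^{17/24}c_N)$ in $L^2_{t,x}$. Its pieces with $K\gg N$ are balanced. By the same lemma and Bernstein's inequality from $L^1_x$ to $L^2_x$, they contribute at most $C\sum_KN^{1/2}c_K\les N^{1/2}c_N$.

The last two terms of $G$ are $O(c_N)$. Altogether,
$$\|G\|_{L^1_tL^2_x}\les T^{1/2}Z^2N^{3/4}c_N.$$
We apply Lemma~\ref{lem:strichartz} to $v$. By \eqref{boundary} and Bernstein's inequality, $\|\Pi_b(u)\|_{L^6_{t,x}}\les N^{1/12-\sigma}E_\sigma$. We conclude that
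\begin{equation}\label{L6}
\|u_N\|_{L^6_{t,x}}\les N^{5/24-\sigma}\big(E_\sigma+T^{1/2}Z^2Z_\sigma\big).
\end{equation}

\subsection*{The bilinear bound}
Let $M\le\frac45N$, and put $Y=\sup_y\|u_Nu_M(\cdot+y)\|_{L^2_{t,x}}$. Let $(\rho,J,S)$ be given by Proposition~\ref{prop:dbp} at frequency $N$. By \eqref{source},
$$\|\rho\|_{L^\infty_tL^1_x}+\|S\|_{L^1_{t,x}}\les N^{-2\sigma}(E_\sigma^2+\eps Z^2Z_\sigma^2).$$
If $M\ge N_0$, let $(\rho',J',S')$ be given by the same proposition at frequency $M$. If $M<N_0$, we use no corrections. We let $\rho'=|u_M|^2$, we let $J'$ be its linear flux, and we let $S'=2\operatorname{Re}\big(\overline{u_M}\,\chi_M(D)(Ru-uu_x)\big)$. In the first case we use \eqref{source} with $\sigma=1/4$, and in the second we use $\|S'\|_{L^1_{t,x}}\les TN_0^{3/2}$. Either way,
$$\|\rho'\|_{L^\infty_tL^1_x}+\|S'\|_{L^1_{t,x}}\les M^{-1/2}(1+\eps Z^4).$$

Translate $(\rho',J',S')$ by $y$. The two conservation laws give
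\begin{align*}
\frac{d}{dt}\iint_{x>x'}\rho(x)\rho'(x')\,dx\,dx'&=\int(J\rho'-\rho J')\,dx\\
&\quad+\iint_{x>x'}\big(S(x)\rho'(x')+\rho(x)S'(x')\big)\,dx\,dx'.
\end{align*}
Integrating in time, we obtain
\begin{equation}\label{morawetz}
\Big|\iint(J\rho'-\rho J')\,dx\,dt\Big|\les N^{-2\sigma}M^{-1/2}\big(E_\sigma^2+\eps Z^6Z_\sigma^2\big).
\end{equation}

Consider first the quartic part of the left side. On $\supp\chi_N\times(-\supp\chi_N)$, the function $g-\omega'(N)$ agrees with a symbol of $\W$ norm at most $C_0(\lambda-1)N^{1/2}$. The constant $C_0$ is independent of $\lambda$, as one sees by rescaling this square to unit size. The same holds at frequency $M>1$. For $M=1$ the corresponding norm is $O(1)$, by the integral formula for $g$ and \eqref{wiener}. By \eqref{kernel} and the Cauchy--Schwarz inequality, the quartic part equals
$$\big(\omega'(N)-\omega'(M)\big)\,\|u_Nu_M(\cdot+y)\|_{L^2_{t,x}}^2$$
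up to an error of at most $\big(2C_0(\lambda-1)N^{1/2}+C\big)Y^2$. Here $\omega'(N)-\omega'(M)\ge0.15\,N^{1/2}$. We fix $\lambda$ so that $2C_0(\lambda-1)\le0.05$, and we take $N_0$ large. Then the supremum over $y$ of the modulus of the quartic part is at least $0.05\,N^{1/2}Y^2$.

Every other term in \eqref{morawetz} is the integral of a product of two expressions. One is $n$-linear, comes from $\rho$ or $J$, and has scale $K\gtrsim N$. The other is $n'$-linear, comes from $J'$ or $\rho'$, and has scale $K'\gtrsim M$. We have $n+n'\ge5$. A quadratic expression occurs only at the scale $N$ or $M$, respectively. The symbol of the product has $\W$ norm at most
$$C\max(K,K')^{1/2}K^{1-n/2}(K')^{1-n'/2}.$$

If $K\approx K'$, this norm is $O(K^{(5-n-n')/2})$. By Lemma~\ref{lem:multi}(c), these terms add up to $O(Z^4N^{-1/24}c_N^2)$.

Otherwise, $K_+=\max(K,K')$ is much larger than $\min(K,K')$. All the frequencies sum to zero, so the expression at scale $K_+$ contains two factors of frequency $\approx K_+$. Pair them with two factors of the other expression and apply \eqref{norm2} twice. Place the remaining factors in $L^\infty$, using \eqref{sums}. The resulting bound is
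$$C\,c_{K_+}^2\,K^{-(n-2)/4}(K')^{-(n'-2)/4}.$$
Now $K_+\gtrsim N$, and any expression of degree at least three has scale $\gtrsim\max(M,N_0)$. So these terms add up to $O(\max(M,N_0)^{-1/4}c_N^2)$.

Since $3\kappa\le1/24$, both sums are $O(\eps Z^4M^{-2\kappa}c_N^2)$, uniformly in $y$. Taking the supremum over $y$ in \eqref{morawetz}, we arrive at
$$N^{1/2}Y^2\les N^{-2\sigma}M^{-2\kappa}\big(E_\sigma^2+\eps Z^6Z_\sigma^2\big).$$
Together with \eqref{L6}, this proves the proposition. \qed

\section{Proof of Corollary~\ref{cor:criterion} and Theorem~\ref{thm:global}}
We begin with a smooth solution of \eqref{eq:main} that is bounded in $H^{1/4}$. Let $\sigma>7/8$ and
$$X(t)=\sum_NN^{2\sigma}\|u_N(t)\|^2\approx\|u(t)\|_{H^\sigma}^2 .$$
Apply Theorem~\ref{thm:smoothing} with $\sigma-\frac1{400}$ in place of $\sigma$, multiply by $N^{2\sigma}$, and sum over $N$. The sum converges because $\frac1{200}<\kappa$. Interpolating with the $L^2$ norm, we obtain for $0\le\tau\le T_0$
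$$X(t+\tau)\le X(t)+C\|u(t)\|_{H^{\sigma-1/400}}^2\le X(t)+CX(t)^{1-\frac1{400\sigma}} .$$
Thus $(1+X)^{1/(400\sigma)}$ increases by a bounded amount in each time step, and
\begin{equation}\label{growth}
\|u(t)\|_{H^\sigma}\le C(1+t)^{200\sigma}.
\end{equation}
The constant depends only on $\sigma$, $R$, $\|u(0)\|_{H^\sigma}$ and the $H^{1/4}$ bound. Taking $\sigma=2$, we see that a smooth solution stays smooth as long as its $H^{1/4}$ norm is bounded.

Now let $u$ be as in Corollary~\ref{cor:criterion}, with $H^{1/4}$ norm at most $A$, and fix $T'<T^*$. Approximate $u(0)$ in $H^\sigma$ by data in $\bigcap_kH^k$. By Theorem~\ref{thm:lwp}, the corresponding solutions eventually exist on $[0,T']$ and converge to $u$ in $C([0,T'];H^\sigma)$. In particular, their $H^{1/4}$ norms are eventually at most $A+1$. By the previous paragraph they are smooth on $[0,T']$ and satisfy \eqref{growth} uniformly. Hence $u$ satisfies \eqref{growth} on $[0,T^*)$. The local existence time depends only on the $H^\sigma$ norm, so $T^*=\infty$. This proves the corollary.

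The same approximation shows that $H^\sigma$ solutions conserve $\|u\|$ and $\mathcal H(u)$. Under either hypothesis of Theorem~\ref{thm:global}, inequality \eqref{coercive} therefore bounds the $H^{1/4}$ norm on the maximal interval of existence. The corollary gives the theorem for positive times. Negative times follow from the symmetry $(x,t)\mapsto(-x,-t)$. \qed

\end{document}
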